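\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\CE{\mathcal{E}}
\def\CC{\mathcal{C}}
\def\CF{\mathcal{F}}
\def\CM{\mathcal{M}}
\def\CR{\mathcal{R}}
\def\one{\mathbf{1}}
\def\n{\mathbf{n}}
\newcommand{\scal}[1]{\langle #1\rangle}

\title{The homogenisation threshold for a highly oscillatory potential in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

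\begin{abstract}
We study the heat equation on the four-dimensional torus with a time-independent potential,
obtained by smoothing white noise at scale $\eps$ and multiplying it by
$\lambda|\log\eps|^{-1/2}$. This problem is critical, so it cannot be treated with finitely many
correctors. We show that it homogenises if $\lambda^2<4\pi^2/3$, with effective diffusivity
$(1-\lambda^2/2\pi^2)^{1/4}$ and explicit Gaussian fluctuations. If $\lambda^2>4\pi^2/3$, no
choice of renormalisation constant gives a non-trivial limit. The threshold is set by the sharp
Sobolev inequality and lies strictly below the value $2\pi^2$ at which perturbation theory diverges.
Earlier results concerned the resolvent and required $\lambda$ to be small.
\end{abstract}

\section{Introduction}

The subject of this article is the heat equation with a large random potential,
\begin{equation}\label{e:orig}
\partial_t u^\eps=\Delta u^\eps+(V_\eps-C_\eps)\,u^\eps\;,\qquad u^\eps(0)=u_0\;,
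\end{equation}
where $V_\eps$ is a centred stationary field with correlation length $\eps$ and $C_\eps$ is a constant
at our disposal. One would like to know how large $V_\eps$ can be before the limit $\eps\to0$ ceases to
be described by a deterministic equation, and what that equation is.

Hairer, Pardoux and Piatnitski \cite{HPP} proved homogenisation in dimension one for potentials that
oscillate faster in space than in time, by removing two correctors from $\log u^\eps$. They
suggested that a larger amplitude, compensated by a diverging $C_\eps$, should lead to a stochastic
limit; see \cite{HS} for a result of this kind. Time-independent potentials were studied in
\cite{IPP,Bal}. In dimension $d\le3$, such a potential produces a random limit at amplitude
$\eps^{-d/2}$, namely the parabolic Anderson model \cite{IPP,GIP,HL}. These results rest on
subcriticality: each corrector is better behaved than the previous one, so finitely many suffice.

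In dimension four, white noise scales like the Laplacian and all correctors are equally important.
The natural amplitude is $\lambda\eps^{-2}|\log\eps|^{-1/2}$, as for marginally relevant polymer
models \cite{CSZ}. Gabriel and Rosati \cite{GR} analysed the perturbation series of the resolvent in
this regime. They identified Gaussian fluctuations with variance proportional to
$(1-\lambda^2/2\pi^2)^{-1}$, and they expect a transition at $\lambda^2=2\pi^2$. Deng and Shen
\cite{DS} proved a Gaussian limit for the resolvent itself when $\lambda$ is sufficiently small, by
expanding to order $|\log\eps|$. To our knowledge, nothing was known for larger $\lambda$, or for the
parabolic problem.

We determine the range of $\lambda$ in which \eqref{e:orig} homogenises, up to its endpoint. It is
$\lambda^2<4\pi^2/3$, and the limit is then the solution to
\begin{equation}\label{e:limit}
Z\,\partial_t u=\Delta u\;,\qquad Z\,u(0)=u_0\;,\qquad
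Z=\Bigl(1-\frac{\lambda^2}{2\pi^2}\Bigr)^{-1/4}\;.
\end{equation}
In contrast with \cite{HPP}, the potential changes the diffusivity.

\begin{remark}\label{r:guess}
Here is a heuristic for the threshold. The optimal constant in the Sobolev inequality on $\R^4$ is
\cite{Aub,Tal}
\begin{equation}\label{e:Sobolev}
\|\nabla v\|_2^2\ge S\|v\|_4^2\;,\qquad S^2=32\pi^2/3\;.
\end{equation}
A potential well therefore binds a state only if its $L^2$ norm is at least $S$. The potential produces
such a well at a given place with probability about $\eps^{S^2/2\lambda^2}$. There are $\eps^{-4}$ places,
so bound states of size $\eps$ appear when $8\lambda^2>S^2$, that is when $\lambda^2>4\pi^2/3$. Optimal
fluctuations of this type are classical in physics \cite{ZL,Sus}; see \cite{HsL} for rigorous results
when $d\le3$. The difficulty is to show that nothing goes wrong earlier, although the effective
coupling grows with the scale. The exponent $1/4$ in \eqref{e:limit} is the one familiar from the
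four-dimensional self-avoiding walk \cite{BBS}.
\end{remark}

\subsection{Assumptions on the potential}

Let $\xi$ be white noise on $\T=(\R/2\pi\Z)^4$.

\begin{assumption}\label{ass:V}
The function $\varrho$ is smooth, even, non-negative, supported in the unit ball, and has
integral one. With $\varrho_\eps=\eps^{-4}\varrho(\cdot/\eps)$ and a fixed $\lambda>0$,
\[
V_\eps=\sqrt g\;\varrho_\eps*\xi\;,\qquad g=\lambda^2/L\;,\qquad L=\log(1/\eps)\;.
\]
\end{assumption}

\subsection{Statement of the result}

\begin{theorem}\label{th:main}
Let $\lambda^2<4\pi^2/3$, let $C_\eps$ be a median of the largest eigenvalue of $\Delta+V_\eps$ on
$\T$, and let $u$ solve \eqref{e:limit}. There are stationary fields $\Psi_\eps$, converging weakly to
$1$ in probability and with $\E\Psi_\eps^2\to Z$, such that the following holds as $\eps\to0$.
\begin{enumerate}
\item[(i)] For $u_0\in L^2(\T)$ and $t>0$, one has $\|u^\eps(t)-\Psi_\eps u(t)\|_{L^4(\T)}\to0$ in
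probability. In particular, $u^\eps(t)\to u(t)$ weakly, in probability.
\item[(ii)] For every $n$, the $n$th eigenvalue of $\Delta+V_\eps-C_\eps$ converges in probability to
the $n$th eigenvalue of $Z^{-1}\Delta$.
\item[(iii)] For smooth $u_0$, there are deterministic functions $\bar u^\eps$, with
$\bar u^\eps(t)\to u(t)$ weakly, such that $\sqrt L\,(u^\eps-\bar u^\eps)$ converges in law to the
solution to
\begin{equation}\label{e:fluct}
Z\,\partial_t v=\Delta v+\lambda Z^2\,u\,\xi\;,\qquad v(0)=0\;.
\end{equation}
The convergence is joint for finitely many positive times and smooth test functions.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:fail}
Let $\lambda^2>4\pi^2/3$, let $u_0$ be continuous and strictly positive, and let $t>0$. Then, for every
choice of deterministic constants $C_\eps$, one has $\bigl|\log\int_\T u^\eps(t,x)\,dx\bigr|\to\infty$
in probability.
\end{theorem}

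\begin{remark}\label{r:res}
The proof also shows that, for $\lambda^2<4\pi^2/3$ and $m>0$, the resolvent
$(m-\Delta-V_\eps+C_\eps)^{-1}$ converges weakly to $\mathcal G=(Zm-\Delta)^{-1}$. After deterministic
centring and multiplication by $\sqrt L$, it converges in law to $\lambda Z^2\mathcal G\xi\mathcal G$.
This confirms the variance of \cite{GR} on the whole of this range. We do not show that the centring
can be replaced by its limit. Nor do we treat the resolvent for $4\pi^2/3\le\lambda^2<2\pi^2$, where it
may well converge although the semigroup does not.
\end{remark}

We do not expand to high order. Instead, we give a mass to the Fourier modes $|p|\le1/r$ and increase
$r$ from $\eps$ to $1$. This regularisation is borrowed from \cite{Wet}; for renormalisation group
approaches to subcritical equations see \cite{Kup,Duch}. Theorem~\ref{th:main} then follows from two
claims, each of which feeds the other.
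\begin{enumerate}
\item As long as the regularised operator satisfies a Sobolev inequality, its inverse is a Lipschitz
function of the noise with constant $O(\sqrt g)$. Second-order perturbation theory then suffices to
compute the moments of the corrector $\Psi_r$.
\item The value found for $\E\Psi_r^4$ implies, through Gaussian concentration, a Sobolev inequality at
the next scale, with no loss in the constant.
\end{enumerate}
Both claims are proved in Section~\ref{sec:bounds}. The theorems are deduced in
Section~\ref{sec:final}.

\begin{remark}
The argument involves a large scale ratio $M$, which is fixed before $\eps$ is sent to $0$. Constants
in $\lesssim$ and $O(\cdot)$ are independent of $M$, of $\eps$ and of the scale. Those in $O_M(\cdot)$
may depend on $M$. The word ``small'' applied to $\eps$ always means small depending on $M$.
\end{remark}

\section{Estimates of $G_r$ and $\Psi_r$}\label{sec:bounds}

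In this section $\lambda^2<4\pi^2/3$. We extend $V_\eps$ periodically and work on $\R^4$, with
\[
H=-\Delta-V_\eps+c\;.
\]
The scales are $r_j=M^{j-J}$ for $0\le j\le J=\lfloor L/\log M\rfloor$, so that $\eps\le r_0<M\eps$ and
$r_J=1$. We put
\[
\tau_j=j\log M/L\;,\qquad \gamma(\tau)=\bigl(1-\lambda^2\tau/2\pi^2\bigr)^{-1}\;.
\]
The constant $c$ will be chosen in Proposition~\ref{p:main}. It always satisfies
$|c|\le2\sqrt g\,r_0^{-2}$, and all estimates are uniform in $c$.

\subsection{Local norms and the regularised resolvent}

We use two standard properties of white noise \cite{Bog,NP}. Call a functional $X$ of $\xi$
\emph{$\alpha$-Lipschitz} if $|X(\xi+h)-X(\xi)|\le\alpha\|h\|_{L^2(\T)}$ for all $h$. Then
\begin{equation}\label{e:conc}
\P(X<\operatorname{med}X-t)\le e^{-t^2/2\alpha^2}\;,\qquad \|X-\E X\|_{L^n(\Omega)}\le C_n\alpha\;.
\end{equation}
Next, let $\xi^t=t\xi+\sqrt{1-t^2}\,\xi'$ with $\xi'$ an independent copy of $\xi$, and let $D$ be the
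Malliavin derivative. Lipschitz functionals satisfy
\begin{equation}\label{e:cov}
\operatorname{Cov}\bigl(X(\xi),X'(\xi^t)\bigr)=\int_0^t\E\scal{DX(\xi),DX'(\xi^s)}\,ds\;.
\end{equation}

Fix a smooth, radially non-increasing function $a$, equal to $1$ for $|p|\le1/2$ and to $0$ for
$|p|\ge1$. Let $A_r$ be the Fourier multiplier $r^{-2}a(rp)$, which decreases with $r$. We use the same
letter for a multiplier, its symbol and its kernel. For real $u\in H^1(\R^4)$, set
\[
\CE_r(u)=\scal{u,(H+A_r)u}\;,\qquad [u]_r^2=r^{-4}\int\|u\|^2_{L^4(B(x,r))}\,dx\;,\qquad
\kappa_r=\inf_{u\ne0}\frac{\CE_r(u)}{[u]_r^2}\;.
\]
The inequalities of Minkowski and H\"older give, for $r\le1$ and periodic $q$,
\begin{equation}\label{e:norm}
\|u\|_4^2+r^{-2}\|u\|_2^2\lesssim[u]_r^2\;,\qquad \int|q|\,u^2\lesssim\|q\|_{L^2(\T)}[u]_r^2\;.
\end{equation}
In particular $\kappa_r$ is $O(\sqrt g)$-Lipschitz.

For bounded Lipschitz $w$, one has the localisation identity
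\begin{equation}\label{e:loc}
\begin{aligned}
\CE_r(wu)&=\scal{w^2u,(H+A_r)u}+\int|\nabla w|^2u^2\\
&\qquad-\frac12\iint A_r(x-y)\bigl(w(x)-w(y)\bigr)^2u(x)u(y)\,dx\,dy\;.
\end{aligned}
\end{equation}
Note that $\int|A_r(x)||x|^2dx$ does not depend on $r$. Hence, if $\zeta=(\zeta_i)$ satisfies
$\sum\zeta_i^2=1$, then
\begin{equation}\label{e:IMS}
\sum_i\CE_r(\zeta_iu)\le\CE_r(u)+C_0\min\bigl\{\|\nabla\zeta\|_\infty^2\|u\|_2^2,\;
\|\nabla\zeta\|_4^2\|u\|_4^2\bigr\}\;,
\end{equation}
with $C_0$ depending only on $a$.

We now fix the constants
\begin{equation}\label{e:const}
\theta_*=\frac{S^2-8\lambda^2}{4S}>0\;,\qquad \eta=\frac{\theta_*}{10S}\;,\qquad
\theta_1=\frac{\eta^2}{30}\;.
\end{equation}
Choose $K\ge1$ so large that there is a partition $\sum\zeta_i^2=1$, with each $\zeta_i$ supported in a
ball of radius $K$, for which $C_0\|\nabla\zeta\|_\infty^2\le\theta_1$. Finally, put
$\theta=\theta_*/(4|B(0,K+1)|)$. None of these constants depends on $M$.

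The dilation $u\mapsto ru(r\,\cdot)$ preserves $\|\nabla u\|_2$, $\|u\|_4$ and the form of the problem,
including the value of $g$. We may therefore work \emph{in units of $r$}. In these units the scale $r$
becomes $1$ and the period becomes $2\pi/r$. We then write $|f|_{n,x}$ for the $L^n$ norm of $f$ on
$B(x,1)$, with respect to normalised Lebesgue measure. Thus $\|f\|_n$ is the $L^n(dx)$ norm of
$|f|_{n,x}$. We put $\scal x=1+|x|$ and $k(x)=\scal x^{-m}$. Bounds involving $k$ hold for every large
$m$, with constants depending on $m$.

For a random operator $X$, the notation $X=O(\alpha)$ means that its kernel satisfies
$\|X(x,y)\|_{L^n(\Omega)}\lesssim\alpha\,k(x-y)$ for all $m$ and $n$. Such bounds multiply under
composition. For a multiplier, they imply that every derivative of the symbol is $O(\alpha)$.

Let $\chi\colon\R\to[0,1]$ be smooth, vanishing below $\theta/4$ and equal to $1$ above $\theta/2$.
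Define
\[
G_r=\chi(\kappa_r)\,(H+A_r)^{-1}\;,\qquad \bar G_r=\E G_r\;,\qquad F_r=G_r-\bar G_r\;.
\]

\begin{lemma}\label{l:decay}
In units of $r\le1$, one has the deterministic bounds
\[
|G_rf|_{4,x}\lesssim\bigl(k*|f|_{4/3,\cdot}\bigr)(x)\;,\qquad
|(D_hG_r)f|_{4,x}\lesssim\sqrt g\,\|h\|_{L^2(\T)}\bigl(k*|f|_{4/3,\cdot}\bigr)(x)\;.
\]
\end{lemma}

\begin{proof}
This is the argument of Combes and Thomas \cite{CT}. If $\kappa_r\ge\theta/4$, then $H+A_r$ is
invertible by \eqref{e:norm}. Let $f\in L^2$ be supported in $B(y,1)$, put $u=(H+A_r)^{-1}f$, and apply
\eqref{e:loc} with $w=\scal{(\cdot-y)/K'}^m\wedge n$. The last two terms of \eqref{e:loc} are at most
$C_m(K')^{-2}\|wu\|_2^2$. For $K'$ large they are absorbed by the left-hand side, so that
$\|wu\|_4\lesssim\|wf\|_{4/3}$. Letting $n\to\infty$ and integrating over $y$ gives the first bound.

The derivative of $(H+A_r)^{-1}$ in the direction $h$ is $(H+A_r)^{-1}q\,(H+A_r)^{-1}$, where
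$q=\sqrt g\,\varrho_\eps*h$. Since $|qf|_{4/3,x}\le|q|_{2,x}|f|_{4,x}$ and $\kappa_r$ is
$O(\sqrt g)$-Lipschitz, the second bound follows from the first.
\end{proof}

By stationarity, $\bar G_r$ is a Fourier multiplier with a real even symbol. Let $P$ be a multiplier
whose symbol, in units of $r$, is a fixed smooth function with compact support. Lemma~\ref{l:decay} and
\eqref{e:conc} show that
\begin{equation}\label{e:PFP}
PG_rP=O(1)\;,\qquad PF_rP=O(\sqrt g)\;.
\end{equation}
In particular, the symbol of $\bar G_r$ has bounded derivatives on bounded sets. Wherever it does not
vanish, we define $\Sigma_r$ by $\bar G_r^{-1}=A_r+\Sigma_r$. The corrector at scale $r$ is
\[
\Psi_r=G_r1/\bar G_r(p=0)\;,
\]
a stationary field with $\E\Psi_r=1$.

\begin{definition}\label{d:reg}
The scale $r$ is \emph{regular} if $\P(\kappa_r<\theta)\le e^{-\sqrt L}$ and, in units of $r$, the
function $\Sigma_r$ is defined for $|p|\le4$ and satisfies there
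\[
|\Sigma_r(0)|\le\sqrt g\;,\qquad \|\nabla^2\Sigma_r(p)-2\,\mathrm{Id}\|\le(\log M)^{-1/2}\;.
\]
\end{definition}

At a regular scale, $\bar G_r$ is bounded above and below on $|p|\le4$. Working in units of $r$, we drop
the index $r$, take $P=a(p/4)$, and set
\[
T=G\,\bar G^{-1}P\;,\qquad W=\bar G^{-1}PFP\,\bar G^{-1}\;.
\]
Then $\Psi=T1$ and $W=O(\sqrt g)$. By Lemma~\ref{l:decay}, the kernel of $T$ satisfies
\begin{equation}\label{e:T}
|T(\cdot,z)|_{4,x}\lesssim k(x-z)\;,\qquad |D_hT(\cdot,z)|_{4,x}\lesssim\sqrt g\,\|h\|_{L^2(\T)}\,k(x-z)\;.
\end{equation}

\begin{lemma}\label{l:comm}
At a regular scale, if $\Phi$ has Fourier transform supported in $|p|\le1$, then
\[
|T\Phi-\Phi(x)\Psi|_{4,x}\lesssim(k*|\nabla\Phi|)(x)\;.
\]
\end{lemma}

\begin{proof}
Since $\nabla\Phi=P\nabla\Phi$, one has
$|\Phi(z)-\Phi(x)|\lesssim\scal{z-x}^{m+1}(k*|\nabla\Phi|)(x)$. Insert this into
$T\Phi-\Phi(x)\Psi=\int T(\cdot,z)(\Phi(z)-\Phi(x))\,dz$ and use \eqref{e:T} with a larger exponent.
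\end{proof}

\subsection{Bounds and convergence of $\Sigma_r$ and $\Psi_r$}

In the next two lemmas, $r$ is a regular scale and $R=Mr\le1$ satisfies
$\P(\kappa_R<\theta)\le e^{-\sqrt L}$. We work in units of $r$ and mark objects at scale $R$ by the
index $+$. The error terms involve $\delta_r=g(\sqrt g+r)$, where $r$ has its original value. Observe
that
\begin{equation}\label{e:sumdelta}
\sum_{j\le J}\delta_{r_j}\le Lg^{3/2}+2g\to0\;.
\end{equation}
Observe also that $e^{-\sqrt L}$ is smaller than every power of $g$. By Lemma~\ref{l:decay}, identities
that hold on the event $\{\kappa_r\wedge\kappa_R\ge\theta\}$ therefore hold in general up to errors
$O_M(g^2)$. We use this without further comment.

\begin{lemma}\label{l:Sigma}
For $|p|\le4/M$, the function $\Sigma_+-\Sigma$ and its first two derivatives are
$O(g)+O_M(\delta_r)$.
\end{lemma}

\begin{proof}
Let $B=A-A_+$, whose symbol is non-negative and supported in $|p|\le1$. Put
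\[
\Gamma=\bar G(1-B\bar G)^{-1}\;,\qquad \CC=\Gamma-\bar G=\bar GB\Gamma\;.
\]
For $|p|\le4$, one has $\Gamma^{-1}=A_++\Sigma\gtrsim|p|^2+M^{-2}$. The symbol $\CC$ is smooth,
supported in $|p|\le1$, and lies between $0$ and $\Gamma$. For $1/M\le|p|\le1$ it equals
$(1+O((\log M)^{-1/2}))|p|^{-2}+O(1)$. Consequently $\CC=O_M(1)$ and
\begin{equation}\label{e:C}
\sup_x|\CC(x)|+\int|p|\,\CC(p)^2dp\lesssim1\;,\qquad
\int\CC(p)^2\frac{dp}{(2\pi)^4}=\frac{\log M}{8\pi^2}+O(\sqrt{\log M})\;.
\end{equation}

The resolvent identity $G_+=G+GBG_+$ can be rewritten as
$G_+=\Gamma+(1+\Gamma B)F(1+BG_+)$. We iterate it and use \eqref{e:PFP} together with
$(1+\Gamma B)\bar G=\Gamma$. With $P'=a(p/2)$, this gives
\begin{equation}\label{e:expand}
P'G_+P'=P'\bigl(\Gamma+\Gamma W\Gamma+\Gamma W\CC W\Gamma\bigr)P'+O_M(g^{3/2})\;.
\end{equation}
Take expectations and invert the symbols. For $|p|\le4/M$, we obtain
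$\Sigma_+=\Sigma-\E[W\CC W]+O_M(g^{3/2})$, and the same holds for derivatives. It remains to show that
$\E[W\CC W]=O(g)+O_M(\delta_r)$.

On $\{\kappa_r\ge\theta\}$, the Malliavin derivative of $\scal{\phi,W\phi'}$ is the periodisation of
$\sqrt g\,\varrho_\eps*(T\phi\;T\phi')$. Let a superscript $s$ denote evaluation at $\xi^s$. By
\eqref{e:cov},
\begin{equation}\label{e:covW}
\begin{aligned}
&\E\bigl[\scal{\phi_1,W\phi_2}\scal{\phi_3,W^t\phi_4}\bigr]\\
&\quad=g\int_0^t\sum_{\n}\E\int\varrho_\eps*(T\phi_1\,T\phi_2)(x)\;
\varrho_\eps*(T^s\phi_3\,T^s\phi_4)(x+\n)\,dx\,ds+\mathrm{Err}\;,
\end{aligned}
\end{equation}
where $\n$ runs over $(2\pi/r)\Z^4$. The term Err comes from the cut-off $\chi$. It is a quadrilinear
form whose kernel is $\lesssim g^2k(z_1-z_2)k(z_3-z_4)$. By \eqref{e:T}, the kernel of the term with
index $\n$ is $\lesssim g\,k(z_1-z_2)k(z_3-z_4)k(z_1-z_3+\n)$.

Now integrate against $\CC(z_2-z_3)$. The term $\n=0$ gives $O(g)$, because $\CC(x)$ is bounded
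uniformly in $M$. For the others we use $\CC=O_M(1)$ and $|\n|\ge2\pi/r$, and find that they add up to
$O_M(gr)$. The term Err gives $O_M(g^2)$.
\end{proof}

To describe the evolution of the corrector, we introduce
\begin{equation}\label{e:nu}
\Lambda_r^s=\E\Bigl[(\varrho_\eps*\Psi_r^2)(0;\xi)\,(\varrho_\eps*\Psi_r^2)(0;\xi^s)\Bigr]\;,\qquad
\nu_r(t)=\int_0^t\Lambda_r^s\,ds\;.
\end{equation}
By \eqref{e:covW}, one should think of $g\nu_r(1)$ as the effective coupling at scale $r$. Fix
$n\le4$, points $x_1,\dots,x_n$ in the support of $\varrho_\eps$, and noises $\xi_1,\dots,\xi_n$, each
equal to $\xi$ or to $\xi^t$. Let $t_{ij}=1$ if $\xi_i=\xi_j$, and $t_{ij}=t$ otherwise. Put
\[
\Lambda_r=\E\prod_{i=1}^n\Psi_r(x_i;\xi_i)\;.
\]
At a regular scale all these quantities are $O(1)$, by \eqref{e:T} and stationarity.

\begin{lemma}\label{l:moments}
One has
\[
\Lambda_R=\Lambda_r\Bigl(1+\frac{g\log M}{8\pi^2}\sum_{i<j}\nu_r(t_{ij})\Bigr)
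+O\bigl(g\sqrt{\log M}\bigr)+O_M(\delta_r)\;.
\]
\end{lemma}

\begin{proof}
Apply the resolvent identity to the constant function $1/\bar G_+(0)$. This yields
$\Psi_+=T(\beta+Y)$, where
\[
\beta=\bar G(0)\bigl(\bar G_+(0)^{-1}+B(0)\bigr)\;,\qquad Y=\bar GB(\Psi_+-1)\;.
\]
By Lemma~\ref{l:Sigma}, $\beta=1+\bar G(0)(\Sigma_+(0)-\Sigma(0))=1+O(g)+O_M(\delta_r)$. The field $Y$
is centred. By \eqref{e:expand}, in every $L^n(\Omega)$ one has
$Y(z)=(\CC W1)(z)+O_M(g)=O_M(\sqrt g)$.

We compute the covariance of $Y$ from \eqref{e:covW}, taking $\phi_1=\CC(\cdot-z)$,
$\phi_3=\CC(\cdot-z')$ and $\phi_2=\phi_4=1$. For $\n=0$, the expectation in \eqref{e:covW} is a
translation invariant bilinear form in $(\phi_1,\phi_3)$. Its kernel is $O(1)$ and has integral
$\Lambda_r^s$, so its symbol is $\Lambda_r^s+O(|p|)$. The remaining terms contribute
$O_M(\delta_r\scal{z-z'})$. Plancherel's formula and \eqref{e:C} now give
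\begin{equation}\label{e:covY}
\E\bigl[Y(z)Y^t(z')\bigr]=\frac{g\log M}{8\pi^2}\,\nu_r(t)
+\scal{z-z'}\Bigl(O\bigl(g\sqrt{\log M}\bigr)+O_M(\delta_r)\Bigr)\;.
\end{equation}

Let $Q(z_1,\dots,z_n)$ be the average of $\prod_iT(x+x_i,z_i;\xi_i)$ over $x\in B(0,1)$. Since $n\le4$,
H\"older's inequality, \eqref{e:T} and \eqref{e:conc} imply that
\[
|Q(z)|\lesssim\prod_ik(z_i)\;,\qquad \|Q(z)-\E Q(z)\|_{L^2(\Omega)}\lesssim\sqrt g\,\prod_ik(z_i)\;.
\]
By stationarity, $\int\E Q=\Lambda_r$ and
\[
\Lambda_R=\E\int Q(z)\prod_i\bigl(\beta+Y(z_i;\xi_i)\bigr)\,dz+O_M(g^2)\;.
\]
We expand the product. The term without $Y$ is $\Lambda_r+O(g)+O_M(\delta_r)$. In the terms linear in
$Y$, we may replace $Q$ by $Q-\E Q$, because $Y$ is centred. They are thus
$\lesssim\sqrt g\,\|Y(0)\|_{L^2(\Omega)}$, which is $O(g\sqrt{\log M})+O_M(\delta_r)$ by \eqref{e:covY}.
In the quadratic terms, we may replace $Q$ by $\E Q$ and $\beta$ by $1$ at a cost $O_M(g^{3/2})$, after
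which \eqref{e:covY} produces the announced sum over pairs. All other terms are $O_M(g^{3/2})$.
\end{proof}

The recursion is started by the following observation.

\begin{lemma}\label{l:init}
Suppose that $\P(\kappa_{r_0}<\theta)\le e^{-\sqrt L}$. In units of $r_0$, and for $|p|\le4$, the
function $\Sigma_{r_0}(p)-|p|^2-c$ and its first two derivatives are $O_M(g)$. Moreover
$|\Psi_{r_0}-1|_{4,x}=O_M(\sqrt g)$ in every $L^n(\Omega)$.
\end{lemma}

\begin{proof}
In these units $|c|\le2\sqrt g$, and $V_\eps(x)=O_M(\sqrt g)$ in every $L^n(\Omega)$. Let
$\Gamma_0=(|p|^2+A+c)^{-1}$. On $\{\kappa_{r_0}\ge\theta\}$, one has
\[
G=\Gamma_0+GV_\eps\Gamma_0=\Gamma_0+\Gamma_0V_\eps\Gamma_0+\Gamma_0V_\eps GV_\eps\Gamma_0\;.
\]
Both claims follow from Lemma~\ref{l:decay} and $\E V_\eps=0$.
\end{proof}

\begin{corollary}\label{c:flow}
Suppose that $r_0,\dots,r_j$ are regular and that $\eps$ is small. Then, for $n\in\{2,4\}$,
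\[
\nu_{r_j}(1)=\gamma(\tau_j)+O\bigl((\log M)^{-1/2}\bigr)\;,\qquad
\E\Psi_{r_j}^n=\gamma(\tau_j)^{n(n-1)/8}+O\bigl((\log M)^{-1/2}\bigr)\;.
\]
\end{corollary}

\begin{proof}
The quantity $\Lambda_r^s$ is an average of quantities $\Lambda_r$ with $n=4$, for which
$\sum_{i<j}\nu_r(t_{ij})=2\nu_r(1)+4\nu_r(s)$. Since $\Lambda_r^s=\nu_r'(s)$, integrating
Lemma~\ref{l:moments} over $s\in[0,1]$ gives
\[
\nu_R(1)=\nu_r(1)+\frac{g\log M}{2\pi^2}\,\nu_r(1)^2+O\bigl(g\sqrt{\log M}\bigr)+O_M(\delta_r)\;.
\]
Now $g\log M=\lambda^2(\tau_{i+1}-\tau_i)$, so this is a perturbed Euler scheme for
$\gamma'=\lambda^2\gamma^2/2\pi^2$. Its initial value is $1+o(1)$ by Lemma~\ref{l:init}. There are at
most $L/\log M$ steps, so by \eqref{e:sumdelta} the errors add up to $O((\log M)^{-1/2})$. As $\nu_r(1)$
is bounded a priori, the first claim follows from the discrete Gronwall lemma. In the same way,
$\E\Psi_r^n$ follows the equation $f'=\binom n2\lambda^2\gamma f/8\pi^2$ with $f(0)=1$, whose solution is
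$\gamma^{n(n-1)/8}$.
\end{proof}

\subsection{Propagation of the Sobolev inequality}

We measure the concentration of a function by $\omega_\ell(u)=\sup_x\|u\|_{L^4(B(x,\ell))}$, with
$\omega_0=0$. Fix an integer $n_0\ge1$. For $R=r_i$, let $\ell(R)=r_{i-n_0}$ if $i\ge n_0$, and
$\ell(R)=0$ otherwise. We say that $(\star)_R$ holds if
\begin{equation}\label{e:star}
\CE_R(u)\ge\theta_*\|u\|_4^2+\theta_1R^{-2}\|u\|_2^2-C_1\,\omega_{\ell(R)}(u)^2
\end{equation}
for every $u$ that is supported in some ball of radius $KR$. This is a Sobolev inequality for functions
that do not concentrate far below the scale $R$. The constant $C_1$ is provided by the next lemma, which
is where the value of the threshold enters.

\begin{lemma}\label{l:star}
There is a constant $C_1$, independent of $M$ and $n_0$, with the following property. Let $M$ be large,
and let $\eps$ be small depending on $M$ and $n_0$. If all scales $r_j\le\ell(R)$ are regular, then
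$(\star)_R$ holds with probability at least $1-e^{-2\sqrt L}$.
\end{lemma}

\begin{proof}
Let $R=r_i$, and put $\tau=\tau_{i-n_0}$ if $i\ge n_0$ and $\tau=0$ otherwise. Fix a ball $U$ of radius
$2KR$. We first show that, with probability tending to $1$, every $u$ supported in $U$ satisfies
\begin{equation}\label{e:typical}
\CE_R(u)\ge(1-5\eta)\,S\,\gamma(\tau)^{-3/4}\|u\|_4^2+\theta_1R^{-2}\|u\|_2^2
-C_1\,\omega_{\ell(R)}(u)^2\;.
\end{equation}
Below, $o(1)$ denotes quantities that do not depend on $u$ and tend to $0$ in probability as
$\eps\to0$, uniformly in $i$ and $c$.

If $i<n_0$, then $\sup_U|V_\eps-c|=o(1)R^{-2}$. Since $\eta|p|^2+A_R\ge\eta R^{-2}/4$, the bound
\eqref{e:typical} follows from \eqref{e:Sobolev}.

Let now $i\ge n_0$. We work in units of the regular scale $\ell(R)$, so that $R=M^{n_0}$, and on the
event $\{\kappa_{\ell(R)}\ge\theta\}$. Write $\omega=\omega_1(u)$ and $B=A-A_R$, and decompose $u$ as
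\[
u=v+w\;,\qquad v=GBu=T\Phi\;,\qquad \Phi=\bar GBu\;.
\]
Expanding $\CE_1(w)$, we find that $\CE_R(u)=\CE_1(w)+\scal{u,Bu}-\scal{Bu,GBu}$. By \eqref{e:PFP}, the
Hilbert--Schmidt norm of $\one_UBFB\one_U$ is $o(1)$, so $G$ may be replaced by $\bar G$ in the last
term. Since $0\le B\bar G\le1$, we have
\[
B-B^2\bar G=B\bar G(A_R+\Sigma)\ge(B\bar G)^2(A_R+\Sigma)\;.
\]
By regularity, $A_R+\Sigma\ge(1-\eta)|p|^2+\eta R^{-2}/10$ on $|p|\le1$. Therefore
\begin{equation}\label{e:F}
\CE_R(u)\ge\CF-o(1)\|u\|_2^2\;,\qquad
\CF:=\CE_1(w)+(1-\eta)\|\nabla\Phi\|_2^2+\frac\eta{10R^2}\|\Phi\|_2^2\;.
\end{equation}

We next bound $u$ in terms of $\CF$. The kernel of $\bar GB$ is integrable uniformly in $R$, even after
taking local suprema. Hence $\|\Phi\|_\infty+\|\nabla\Phi\|_\infty\lesssim\omega$, and \eqref{e:T} gives
$\omega_1(v)+\omega_1(w)\lesssim\omega$. As $\CE_1(w)\ge\theta[w]_1^2$, it follows that
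\[
\|w\|_2^2+\|\nabla\Phi\|_2^2\lesssim\CF\;,\qquad
\|w\|_4^4+\|\nabla\Phi\|_4^4\lesssim\omega^2\bigl([w]_1^2+\|\nabla\Phi\|_2^2\bigr)\lesssim\omega^2\CF\;.
\]
Let $\Lambda=\E\Psi^4$. By \eqref{e:T} and \eqref{e:conc}, one has
$|\Psi|_{4,x}=\Lambda^{1/4}+O(\sqrt g)$ in every $L^n(\Omega)$. Also
$|\Phi(x)|\le C_R\|u\|_2\,k(x-x_U)$, where $x_U$ is the centre of $U$. Taking the $L^n(dx)$ norm in
Lemma~\ref{l:comm}, we obtain, for $n\in\{2,4\}$,
\[
\|v\|_n\le\Lambda^{1/4}\|\Phi\|_n+O(\|\nabla\Phi\|_n)+o(1)\|u\|_2\;.
\]
For $M$ large, Corollary~\ref{c:flow} gives $\Lambda\le(1+\eta)\gamma(\tau)^{3/2}<6$. The case $n=2$ then
shows that $R^{-2}\|u\|_2^2\le30\,\CF/\eta$. The case $n=4$ and \eqref{e:Sobolev} give
\[
\|u\|_4\le\Bigl(\frac{\Lambda^{1/2}}{(1-\eta)S}+o(1)\Bigr)^{1/2}\CF^{1/2}
+O\bigl(\omega^{1/2}\CF^{1/4}\bigr)\;,
\]
so that $\|u\|_4^2\le\Lambda^{1/2}\CF/((1-2\eta)S)+O(\omega^2)$ by Young's inequality. Finally,
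\eqref{e:F} now implies $\CE_R(u)\ge(1-2\eta)\CF+\eta\CF$. Bounding the first summand below with the
$L^4$ estimate and the second with the $L^2$ estimate proves \eqref{e:typical}.

We return to the original units and consider
\[
X_U=\inf_{\operatorname{supp}u\subset U}
\frac{\CE_R(u)-\theta_1R^{-2}\|u\|_2^2+C_1\omega_{\ell(R)}(u)^2}{\|u\|_4^2}\;.
\]
By \eqref{e:typical}, its median is at least $(1-5\eta)S\gamma(\tau)^{-3/4}$. If $2KR<\pi$, then $U$
embeds in $\T$, and $X_U$ is $\sqrt g$-Lipschitz by the Cauchy--Schwarz inequality. We apply
\eqref{e:conc} with $t^2=8g\log(1/R)+6g\sqrt L$, noting that $t^2\le8\lambda^2(1-\tau)+o(1)$. With
probability at least $1-R^4e^{-3\sqrt L}$,
\begin{equation}\label{e:XU}
X_U\ge S\gamma(\tau)^{-3/4}-\sqrt{8\lambda^2(1-\tau)}-5\eta S-o(1)\;.
\end{equation}
If $2KR\ge\pi$, then $X_U$ is $O(\sqrt g)$-Lipschitz and $\log(1/R)=O(1)$. A deviation $t=o(1)$ then
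suffices, so \eqref{e:XU} holds with the same probability.

By convexity, and because $3S^2/4\pi^2=8$,
\begin{equation}\label{e:tangent}
S^2\gamma(\tau)^{-3/2}\ge S^2\Bigl(1-\frac{3\lambda^2\tau}{4\pi^2}\Bigr)
=8\lambda^2(1-\tau)+(S^2-8\lambda^2)\;.
\end{equation}
The first two terms in \eqref{e:XU} are each at most $S$, so their difference is at least
$(S^2-8\lambda^2)/2S=2\theta_*$. By \eqref{e:const}, we conclude that $X_U\ge\theta_*$. Up to
periodicity, $O(R^{-4})$ balls $U$ suffice to contain all balls of radius $KR$, and a union bound
completes the proof.
\end{proof}

The last term in \eqref{e:star} is removed by a deterministic argument, a quantitative form of
concentration-compactness \cite{Lions}.

\begin{lemma}\label{l:cc}
For every $M\ge2$, there is a choice of $n_0$ such that the following holds. If $(\star)_{r_i}$ holds
for all $r_i\le R$, then $\kappa_R\ge\theta$.
\end{lemma}

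\begin{proof}
Put $\sigma=\theta_*/4$ and fix a ball $U$ of radius $KR$. We claim that
\begin{equation}\label{e:claim}
\CE_R(u)\ge\sigma\|u\|_4^2+\theta_1R^{-2}\|u\|_2^2\qquad\text{if }\operatorname{supp}u\subset U\;.
\end{equation}
Granting this, apply \eqref{e:IMS} to the partition used to define $K$, dilated by $R$. This gives
$\CE_R(u)\ge\sigma\sum_i\|\zeta_iu\|_4^2$ for every $u$. On the other hand, $\|u\|_{L^4(B(x,R))}^2$ is at
most the sum of $\|\zeta_iu\|_4^2$ over those $\zeta_i$ whose support meets $B(x,R)$. Hence
$[u]_R^2\le|B(0,K+1)|\sum_i\|\zeta_iu\|_4^2$, and $\kappa_R\ge\theta$.

Suppose that \eqref{e:claim} fails. For $\mu\ge0$, let
$\CF_\mu(u)=\CE_R(u)+(\mu-\theta_1R^{-2})\|u\|_2^2$. The infimum of $\CF_\mu(u)/\|u\|_4^2$ over $u$
supported in $U$ is continuous in $\mu$. It is less than $\sigma$ for $\mu=0$. It is at least
$S>\sigma$ for large $\mu$, since $V_\eps$ is bounded. Fix $\mu$ for which it equals $\sigma$, and write
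$\CF=\CF_\mu$.

Let $\beta=\sigma/(2C_1+2\sigma)$, and choose $u$ supported in $U$ with $\|u\|_4=1$ and
$\CF(u)\le\sigma(1+\beta^2/4)$. Choose $\ell$ and $x$ such that
$\omega_\ell(u)=\|u\|_{L^4(B(x,\ell))}=\beta$.

Given $\ell'>0$ and $b>1$, let $(\zeta_1,\zeta_2)=(\cos\phi,\sin\phi)$. Here $\phi$ vanishes on
$B(x,\ell')$, equals $\pi/2$ outside $B(x,b\ell')$, and is affine in $\log|\cdot-x|$ in between. Then
$\|\nabla\zeta\|_4^4\lesssim(\log b)^{-3}$. By \eqref{e:IMS}, there is thus a value of $b$, depending
only on $\sigma$ and $\beta$, such that for every $\ell'$
\begin{equation}\label{e:split}
\CF(\zeta_1u)+\CF(\zeta_2u)\le\sigma(1+\beta^2/2)\;.
\end{equation}

First take $\ell'=\ell$. Then $\|\zeta_1u\|_4^2\ge\beta^2$, so \eqref{e:split} and the choice of $\mu$
give $\|\zeta_2u\|_4^2\le1-\beta^2/2$. Consequently $\int_{B(x,b\ell)}u^4\ge\beta^2/2$.

Now take $\ell'=b\ell$ and put $v=\zeta_1u$. Then $\|v\|_4^2\ge\beta/2$, and $v$ is supported in
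$U\cap B(x,b^2\ell)$. For any $R'$,
\[
\scal{v,A_{R'}v}\le(R')^{-2}\|v\|_2^2\lesssim(b^2\ell/R')^2\|v\|_4^2\;.
\]
Thus $\scal{v,A_{R'}v}\le\sigma\|v\|_4^2$ whenever $R'\ge b'\ell$, for a suitable constant $b'\ge b^2$.
Let $R'$ be the smallest scale $r_i\le R$ with $r_i\ge b'\ell$, or $R'=R$ if there is none. Choose $n_0$
with $M^{n_0-1}\ge b'$. Then $\ell(R')\le\ell$, since either $R'=r_0$ or $R'\le Mb'\ell$. In all cases,
$v$ is supported in a ball of radius $KR'$ and
\[
\CF(v)\ge\CE_{R'}(v)-\theta_1(R')^{-2}\|v\|_2^2-\sigma\|v\|_4^2\ge3\sigma\|v\|_4^2-C_1\beta^2\;,
\]
by $(\star)_{R'}$. Moreover $\CF(\zeta_2u)\ge\sigma\|\zeta_2u\|_4^2\ge\sigma(1-\|v\|_4^2)$. Inserting
both bounds into \eqref{e:split}, we obtain
$\sigma\beta\le2\sigma\|v\|_4^2\le(C_1+\sigma/2)\beta^2$. This contradicts the choice of $\beta$.
\end{proof}

We can now close the induction and choose $c$.

\begin{proposition}\label{p:main}
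If $M$ is large and $\eps$ is small, there is a value of $c$ for which all the scales $r_0,\dots,r_J$
are regular.
\end{proposition}

\begin{proof}
Fix $n_0$ as in Lemma~\ref{l:cc}. Since $J\le L$, Lemmas~\ref{l:star} and~\ref{l:cc} show that
\begin{equation}\label{e:step}
r_0,\dots,r_{j-1}\text{ regular}\qquad\Longrightarrow\qquad
\P(\kappa_{r_j}<\theta)\le e^{-\sqrt L}\;.
\end{equation}
For $j=0$ the hypothesis is empty.

Let $m_j(c)=r_j^2\Sigma_{r_j}(0)$, which is continuous in $c$ wherever it is defined. We construct
nested closed intervals $I_j$ such that $r_0,\dots,r_j$ are regular for $c\in I_j$, and $m_j$ maps $I_j$
onto $[-\sqrt g,\sqrt g]$. By \eqref{e:step} and Lemma~\ref{l:init}, $m_0(c)=r_0^2c+O_M(g)$ for
$|c|\le2\sqrt g\,r_0^{-2}$. The intermediate value theorem then provides $I_0$.

Given $I_j$, the implication \eqref{e:step} allows us to apply Lemma~\ref{l:Sigma} for all $c\in I_j$.
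It gives $m_{j+1}=M^2m_j+O_M(g)$, so some closed interval $I_{j+1}\subset I_j$ is mapped by $m_{j+1}$
onto $[-\sqrt g,\sqrt g]$. It remains to check the condition on the Hessian, which does not depend on
the choice of units. Summing Lemma~\ref{l:Sigma} over the previous steps, we find for
$|p|\le4/r_{j+1}$ that
\[
\|\nabla^2\Sigma_{r_{j+1}}(p)-2\,\mathrm{Id}\|\le O(gJ)+O_M\Bigl(g+\sum_i\delta_{r_i}\Bigr)
=O(1/\log M)+o(1)\;.
\]
This is less than $(\log M)^{-1/2}$ for $M$ large and $\eps$ small. Any $c\in I_J$ has the required
property.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M=M(\eps)$ tend to infinity so slowly that Proposition~\ref{p:main} and Corollary~\ref{c:flow}
apply, and that the errors $O_M(\sqrt g)$ below still tend to $0$. Take $c$ from
Proposition~\ref{p:main}. We first prove the theorem with $C_\eps=c$. Part (ii) then shows that the
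median in the statement is $c+o(1)$. Replacing $c$ by the median multiplies $u^\eps(t)$ by a
deterministic factor tending to $1$, which affects none of the claims.

By Lemma~\ref{l:decay}, our operators act on periodic functions, and we now regard them as operators on
$\T$. There, $A_1$ is the projection $\Pi$ onto constants. We work on the event
$\{\kappa_1\wedge\kappa_r\ge\theta\}$, where $r=1/M$. Its probability tends to $1$. On it, $H+\Pi$ is
positive and its inverse $G_1$ is bounded from $L^{4/3}$ to $L^4$, uniformly in $\eps$.

Put $\Psi_\eps=\Psi_r$ and $\psi_p=\Psi_\eps e_p$, where $(e_p)_{p\in\Z^4}$ is the orthonormal Fourier
basis. By \eqref{e:T} and \eqref{e:conc}, the averages of $\Psi_\eps$ and $\Psi_\eps^2$ over balls of
radius $r$ differ from their means by $O(\sqrt g)$. These means are $1$ and $Z+o(1)$, by
Corollary~\ref{c:flow}. Also $\|\Psi_\eps\|_4\lesssim1$. Hence, in probability,
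\begin{equation}\label{e:ortho}
\scal{\psi_p,\psi_q}\to Z\,\one_{p=q}\;,\qquad \scal{\psi_p,f}\to\scal{e_p,f}\quad\text{for }f\in L^2(\T)\;.
\end{equation}
For a function $h$ on $\Z^4$, let $\CM_n[h]=\sum_{|p|\le n}h(p)\,\psi_p\scal{\psi_p,\cdot}$. We write
$X\approx\CM[h]$ if $\|X-\CM_n[h]\|_{L^2\to L^4}$ tends to $0$ in probability when first $\eps\to0$ and
then $n\to\infty$.

\medskip\noindent\emph{Step 1: the regularised resolvent.}
We use the notation of Lemma~\ref{l:Sigma} for the last step, from $r$ to $1$. Two applications of the
resolvent identity give $G_1=G_r+G_r(B+BG_1B)G_r$. By \eqref{e:expand}, the operator $G_1$ on the right
can be replaced by $\Gamma$ at a cost $O_M(\sqrt g)$. Since $\bar G_r(B+B\Gamma B)\bar G_r=\CC$, we get
\[
G_1=G_r+T\CC T^*+O_M(\sqrt g)
\]
as operators from $L^2$ to $L^4$. By Lemma~\ref{l:decay} and Young's inequality,
$\|G_r\|_{L^2\to L^4}\lesssim r$. By \eqref{e:T}, the operator $T$ is uniformly bounded on $L^2$ and on
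$L^4$.

In the present units, $0\le\CC(p)\lesssim(1+|p|^2)^{-1}$. By Sobolev embedding, the modes $|p|>n$
therefore contribute $O(1/n)$ to $T\CC T^*$. For fixed $p$, regularity gives
$\CC(p)\to h_0(p):=(|p|^2+\one_{p=0})^{-1}$, and Lemma~\ref{l:comm} gives
$\|Te_p-\psi_p\|_4\lesssim r|p|$. Thus $G_1\approx\CM[h_0]$.

\medskip\noindent\emph{Step 2: functional calculus.}
Let $\CR=(H+2)^{-1}$. Since $H+2\ge G_1^{-1}$, it is uniformly bounded from $L^{4/3}$ to $L^4$. Let
$h_1(p)=(|p|^2+2Z)^{-1}$. By \eqref{e:ortho}, for $|p|\le n$,
\[
\bigl(1+\CM_n[h_0](2-\Pi)\bigr)\psi_p=h_0(p)\,(|p|^2+2Z)\,\psi_p+o(1)\;.
\]
Together with Step~1, this shows that $(1+G_1(2-\Pi))\CM_n[h_1]-G_1$ tends to $0$ in the sense above.
We multiply by $1-\CR(2-\Pi)$, which is the inverse of $1+G_1(2-\Pi)$ and is uniformly bounded on $L^4$.
The result is $\CR\approx\CM[h_1]$.

By \eqref{e:ortho}, the vectors $Z^{-1/2}\psi_p$ are asymptotically orthonormal. The eigenvalues of
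$\CR$ therefore converge to the numbers $x_p=(2+|p|^2/Z)^{-1}$, which proves (ii). Moreover,
$\CR f(\CR)\approx\CM[Z^{-1}x_pf(x_p)]$ for every polynomial $f$, and hence, by uniform approximation,
for every continuous $f$. In particular, for $t>0$ and $m>0$,
\begin{equation}\label{e:semigroup}
e^{-tH}\approx\CM\bigl[Z^{-1}e^{-t|p|^2/Z}\bigr]\;,\qquad
(H+m)^{-1}\approx\CM\bigl[(|p|^2+Zm)^{-1}\bigr]\;.
\end{equation}
Applying the first relation to $u_0$ and using \eqref{e:ortho} proves (i).

\medskip\noindent\emph{Step 3: fluctuations.}
Fix $m>0$, and let $\kappa$ be the infimum of $\scal{v,(H+m)v}/\|v\|_4^2$ on $\T$. It is
$\sqrt g$-Lipschitz. By (ii) and the bound on $\CR$, there is $\kappa_0>0$ such that
$\P(\kappa\ge\kappa_0)\to1$. Put $\tilde\chi=\chi(\theta\kappa/\kappa_0)$ and
$\bar u^\eps=\E[\tilde\chi u^\eps]$. On the support of $\tilde\chi$, the spectral theorem gives
$\|e^{-sH}\|_{L^2\to L^4}\lesssim s^{-1/2}$ for bounded $s$. Hence $\bar u^\eps(t)\to u(t)$ weakly.

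For smooth $\varphi$, let $X=g^{-1/2}\tilde\chi\,\scal{\varphi,u^\eps(t)}$. On $\{\kappa\ge\kappa_0\}$,
Duhamel's formula gives
\[
DX=\varrho_\eps*\int_0^t\bigl(e^{-sH}u_0\bigr)\bigl(e^{-(t-s)H}\varphi\bigr)\,ds\;.
\]
The same formula, together with the bound on $e^{-sH}$, shows that $X$ is $O(1)$-Lipschitz. By (i) and
dominated convergence, $DX-\varrho_\eps*(\Psi_\eps^2\phi)\to0$ in $L^2(\T)$ in probability, where
\[
\phi=Z^{-1}\int_0^tu(s)\;e^{(t-s)\Delta/Z}\varphi\;ds\;.
\]
As in the proof of \eqref{e:ortho}, the averages over balls of radius $r$ of the product in
\eqref{e:nu} differ from $\Lambda_r^s$ by $O(\sqrt g)$. Since $\phi$ is continuous and
$\nu_r(1)\to\gamma(1)=Z^4$, it follows that
\[
\int_0^1\scal{DX(\xi),DX(\xi^s)}\,ds\to Z^4\|\phi\|_2^2\qquad\text{in }L^1(\Omega)\;.
\]
We now use the Malliavin--Stein argument \cite{NP}. Let $\Xi$ be the characteristic function of
$X-\E X$. Applying \eqref{e:cov} to $e^{i\alpha(X-\E X)}$ and $X$, we find that
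$\Xi'(\alpha)=-\alpha Z^4\|\phi\|_2^2\,\Xi(\alpha)+o(1)$, locally uniformly in $\alpha$. Thus
$\sqrt L\,\scal{\varphi,u^\eps(t)-\bar u^\eps(t)}$ converges in law to $\lambda Z^2\xi(\phi)$. This is
$\scal{\varphi,v(t)}$ for the solution $v$ to \eqref{e:fluct}. The argument applies equally to linear
combinations, which proves (iii).

For Remark~\ref{r:res}, take $X=g^{-1/2}\tilde\chi\,\scal{\varphi,(H+m)^{-1}\varphi'}$ instead. The
second relation in \eqref{e:semigroup} leads to the same conclusion, with
$\phi=(\mathcal G\varphi)(\mathcal G\varphi')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fail}]
Let $\mu_\eps$ be the largest eigenvalue of $\Delta+V_\eps$ on $\T$. We show that $\mu_\eps$ governs the
total mass, and that it fluctuates too much to be compensated by a constant.

Since $S<\sqrt8\,\lambda$, we can dilate an approximate optimiser of \eqref{e:Sobolev} to obtain a
smooth, compactly supported $v$ with $\|\nabla v\|_2^2<\sqrt8\,\lambda\,\|\varrho*v^2\|_2$. Put
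$v_x=\eps^{-1}v((\cdot-x)/\eps)$. The variable $\int V_\eps v_x^2$ is Gaussian with variance
$g\|\varrho*v^2\|_2^2$, and one can choose of order $\eps^{-4}$ points $x$ for which these variables
are independent. Their maximum converges in probability to $\sqrt8\,\lambda\|\varrho*v^2\|_2$. As
$\|\nabla v_x\|_2=\|\nabla v\|_2$ and $\|v_x\|_2=\eps\|v\|_2$, there is $b>0$ such that
\begin{equation}\label{e:big}
\P(\mu_\eps\ge2b\eps^{-2})\to1\;.
\end{equation}

For a cube $Q$ of side at most $\eps$, Gaussian concentration gives, for each fixed $s>0$ and small
$\eps$,
\begin{equation}\label{e:cube}
\P\Bigl(\sup_Q|V_\eps|>s\eps^{-2}\Bigr)\le\eps^{c_0s^2}\;,
\end{equation}
where $c_0>0$ depends only on $\lambda$ and $\varrho$. In particular,
$\|V_\eps\|_\infty\lesssim\eps^{-2}$ with probability tending to $1$. Let $\phi$ be the positive
eigenfunction for $\mu_\eps$, with $\|\phi\|_2=1$. On this event and the one in \eqref{e:big}, the
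Feynman--Kac formula gives $\phi\lesssim e^{\eps^2\Delta}\phi\lesssim\eps^{-2}$, so that
$\int\phi\gtrsim\eps^2$. By the spectral theorem, $\scal{1,e^{t(\Delta+V_\eps)}1}$ lies between
$e^{t\mu_\eps}(\int\phi)^2$ and $e^{t\mu_\eps}|\T|$. Since $u_0$ is bounded above and below, we conclude
that, with probability tending to $1$,
\begin{equation}\label{e:mass}
\log\int_\T u^\eps(t,x)\,dx=t(\mu_\eps-C_\eps)+O(L)\;.
\end{equation}

Let $\mathsf N$ be the standard normal distribution function, and put
$f(s)=\mathsf N^{-1}(\P(\mu_\eps\le s))$. Ehrhard's inequality \cite{Ehr} states that
$\mathsf N^{-1}\circ\P$ is concave under Minkowski combinations of convex sets. Since $\mu_\eps$ is a
convex function of $V_\eps$, the function $f$ is concave. Royen's inequality \cite{Roy} states that
symmetric convex events are positively correlated. Combining it with \eqref{e:cube}, we find
$\alpha\in(0,1)$ such that
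\[
\P(\mu_\eps\le b\eps^{-2})\ge\P\bigl(\|V_\eps\|_\infty\le b\eps^{-2}\bigr)
\ge\exp\bigl(-O(\eps^{2\alpha-4})\bigr)\;.
\]
Hence $-f(b\eps^{-2})\lesssim\eps^{\alpha-2}$. By concavity, for $s\ge2b\eps^{-2}$,
\[
f'(s)\le\frac{f(s)-f(b\eps^{-2})}{b\eps^{-2}}\lesssim\eps^2|f(s)|+\eps^\alpha\;.
\]
On this half-line, $\mu_\eps$ therefore has the density $\mathsf N'(f)f'\lesssim\eps^\alpha$. Together
with \eqref{e:big}, this shows that $\P(|\mu_\eps-C_\eps|\le L^2)\to0$ for every choice of $C_\eps$. The
claim follows from \eqref{e:mass}.
\end{proof}

\end{document}
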